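\documentclass[11pt]{article}

\usepackage[margin=1.07in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\id}{\operatorname{id}}
\newcommand{\codim}{\operatorname{codim}}

\title{Convergence of Formal Equivalences at Complex Tangents\\ without a Bishop Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M\subset\C^n$, $n\ge5$, be a germ of a real-analytic submanifold of real dimension $n$. Assume that its complex tangent space at the origin has dimension at least two, or is one-dimensional and degenerate. We prove that, unless $M$ belongs to a set of infinite codimension, every formal equivalence from $M$ to a real-analytic submanifold converges. The quadratic part of $M$ is otherwise arbitrary, and no small-divisor condition is needed.
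\end{abstract}

\section{Introduction}

Let $M$ be a germ at the origin of a real-analytic submanifold of $\C^n$ of real dimension $n$, and let $p$ be the complex dimension of $T_0M\cap iT_0M$. The origin is a complex tangent if $p\ge1$. When $p=1$, put $s=(\operatorname{Re}z_2,\dots,\operatorname{Re}z_{n-1})$ and write $M$ as
\begin{equation}\label{eq:bishop}
z_n=\alpha z_1\overline z_1+\beta\overline z_1^{\,2}+\beta'z_1^2+O(|s||z_1|+|s|^2)+O(3),\qquad
\operatorname{Im}z_j=O(2)\quad(1<j<n).
\end{equation}
If $(\alpha,\beta)\ne(0,0)$, the number $\gamma=|\beta/\alpha|\in[0,\infty]$ is the invariant of Bishop \cite{Bis65}. We say that the origin is a \emph{complex tangent without a Bishop invariant} if $p\ge2$, or if $p=1$ and $\alpha=\beta=0$. Such points cannot always be perturbed away. For instance, a complex tangent of dimension $p$ is a condition of real codimension $2p^2$, so points with $p=2$ occur stably when $n\ge8$.

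A central question in the subject is whether formal equivalence of such germs implies holomorphic equivalence. Moser and Webster \cite{MW83} attached a pair of holomorphic involutions to a point with $\gamma\ne0$. The composition of these involutions has eigenvalues $\mu^{\pm1}$ with $\mu+\mu^{-1}=\gamma^{-2}-2$. If $0<\gamma<1/2$, then $|\mu|\ne1$, and their normalization converges. For surfaces with $\gamma=0$, the question was answered positively by Moser \cite{Mos85} and by Huang and Yin \cite{HY09}.

At a hyperbolic point, where $\gamma>1/2$, one has $|\mu|=1$, and the answer is negative \cite{MW83}. Even formal equivalence to the Bishop quadric involves small divisors. It implies holomorphic equivalence when $\mu$ is Diophantine \cite{Gon94} or Brjuno \cite{GS16}, but not for every $\mu$ \cite{Gon04}. Chen \cite{Che26} recently constructed a counterexample for each non-Brjuno $\mu$ that is not a root of unity. By taking products, Chen also obtained counterexamples with $p=2$, and raised the question of the role of the Brjuno condition in higher dimensions.

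Much less is known when $p\ge2$. The closest work is that of Gong and Stolovitch \cite{GS16,GS19}; see also their survey \cite[Section~10]{GS26}. They assume that $n=2p$ and that each projection of the complexification has $2^p$ deck transformations. Their convergence theorems require in addition either an abelian singularity with conditions on its eigenvalues, or formal equivalence to a quadric together with a small-divisor condition. The existence of these deck transformations is a strong restriction on $M$.

Our main result needs none of these hypotheses. Let $\mathcal J^m$ be the real vector space of $m$-jets of maps $(\R^n,0)\to(\C^n,0)$.

\begin{theorem}\label{thm:main}
Let $n\ge5$. There are real algebraic sets $Z_m\subset\mathcal J^m$, with $\codim Z_m\to\infty$, that have the following property. Let $M\subset\C^n$ be parametrized by a real-analytic immersion $\varphi:(\R^n,0)\to(\C^n,0)$, and let the origin be a complex tangent without a Bishop invariant. Assume that, for some $m$, the $m$-jet of $\varphi$ is not in $Z_m$. Then every formal equivalence from $M$ to a germ of a real-analytic submanifold of $\C^n$ converges. Moreover, these equivalences are determined by their jets of a fixed finite order.
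\end{theorem}

Since $\codim Z_m\to\infty$, any finite jet of $M$ may be prescribed. For example, one may start from a product of three hyperbolic quadrics with non-Brjuno multipliers, or from a manifold that is tangent to $\C^2\times\R^{n-4}$ to high order. After a generic polynomial perturbation of high order, all formal equivalences converge, whatever the remaining terms are. So at these points divergence is a phenomenon of infinite codimension, for every choice of multipliers. In particular, the conclusion holds at \emph{every} complex tangent without a Bishop invariant of a generic compact $n$-manifold in $\C^n$ (Corollary~\ref{cor:generic}).

Neither hypothesis on $M$ can be omitted. The product of one of Chen's surfaces with two Bishop quadrics has a divergent formal equivalence, so the exceptional set is not empty. At a point with a Bishop invariant, there are in general divergent formal automorphisms (Proposition~\ref{prop:bishop}).

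We now describe the proof. Let $f$ and $g$ be the holomorphic extensions of $\varphi$ and $\overline\varphi$. They need not have any deck transformation at the origin. However, each has a local involution at every nearby fold point, and a common fold point has a multiplier $\mu$. The first step is to observe that this multiplier has no limit at a complex tangent without a Bishop invariant. We can therefore approach the origin along a complex arc of common fold points with $\mu=2$. After a rescaling along the arc, the convergent case of the Moser--Webster theory applies, and it yields one convergent invariant function.

One function is not enough. In the second step we bring in another sheet of $f$. We choose the arc so that $g$ also folds at a second point of the same fibre of $f$. This supplies a third involution, which turns the one invariant function into $n$ independent ones. Altogether we impose $n+4$ equations on two points of $\C^n$, and this is the reason for the assumption $n\ge5$. Finally, a formal equivalence must carry these $n$ functions to convergent functions, and this forces it to converge.

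The last step combines the theorems of Artin \cite{Art68} and of Gabrielov \cite{Gab73} and Eakin--Harris \cite{EH77}. This combination is standard in the study of formal CR maps; see \cite{BER00,Mir02}. The infinite codimension is obtained by Tougeron's method of transversality away from the origin \cite{Tou72}.

Section~\ref{sec:prelim} contains the definitions and the results that we quote. Section~\ref{sec:criterion} proves a convergence criterion for pairs of holomorphic maps. Section~\ref{sec:proof} shows that the criterion holds outside a set of infinite codimension, and deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs of maps}

A \emph{pair} $(f,g)$ consists of two holomorphic germs $(\C^n,0)\to(\C^n,0)$. A \emph{formal equivalence} from $(f,g)$ to a pair $(f',g')$ is a triple $(\Phi,F,G)$ of invertible formal maps of $(\C^n,0)$ such that
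$$
f'\circ\Phi=F\circ f,\qquad g'\circ\Phi=G\circ g.
$$
The pair of $M$ is given by $f(x)=\varphi(x)$ and $g(x)=\overline{\varphi(\overline x)}$. The kernels of $df(0)$ and $dg(0)$ are conjugate and have dimension $p$. They meet only in $0$, because $\varphi$ is an immersion on $\R^n$. A formal equivalence $F$ from $M$ to $M'$ satisfies $F\circ\varphi=\varphi'\circ\Phi$ for a real formal change of parameters $\Phi$. It thus gives a formal equivalence $(\Phi,F,\overline F)$ of pairs.

Suppose that nonzero vectors $a,b$ and nonzero covectors $\ell,\ell'$ satisfy
\begin{equation}\label{eq:kernels}
df(x)a=0,\qquad \ell\,df(x)=0,\qquad dg(x)b=0,\qquad \ell'\,dg(x)=0.
\end{equation}
We then write
$$
f_{aa}=\ell\,d^2f(x)(a,a),\quad f_{ab}=\ell\,d^2f(x)(a,b),\quad
g_{ab}=\ell'd^2g(x)(a,b),\quad g_{bb}=\ell'd^2g(x)(b,b).
$$

\begin{definition}\label{def:degenerate}
A pair is \emph{degenerate} if \eqref{eq:kernels} has a solution at $x=0$ such that $a$ and $b$ are linearly independent and $f_{aa}=f_{ab}=g_{ab}=g_{bb}=0$.
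\end{definition}

\begin{lemma}\label{lem:degenerate}
If the origin is a complex tangent of $M$ without a Bishop invariant, then the pair of $M$ is degenerate.
\end{lemma}

\begin{proof}
For $p=1$, use \eqref{eq:bishop} with $a=\partial_{\overline z_1}$ and $b=\partial_{z_1}$. The four numbers are $2\beta$, $\alpha$, $\overline\alpha$, $2\overline\beta$, and they vanish.

For $p\ge2$, choose two-dimensional subspaces $E\subset\ker df(0)$ and $E'\subset\ker dg(0)$. Apply to $d^2f(0)$ two independent covectors that annihilate the image of $df(0)$. This gives a symmetric bilinear map $\mathsf f$ with values in $\C^2$. Define $\mathsf g$ in the same way. The equations
$$
\det\bigl(\mathsf f(a,a),\mathsf f(a,b)\bigr)=0,\qquad
\det\bigl(\mathsf g(a,b),\mathsf g(b,b)\bigr)=0
$$
have bidegrees $(3,1)$ and $(1,3)$ on $\mathbb P(E)\times\mathbb P(E')$. Hence they have a common solution. The vanishing of the two determinants provides $\ell$ and $\ell'$. The vectors $a,b$ are independent because $E\cap E'=0$.
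\end{proof}

\subsection{Folds and the Moser--Webster function}

The map $f$ \emph{folds} at $x$ if $df(x)$ has corank one and $f_{aa}\ne0$. In suitable coordinates it is then $(u_1^2,u_2,\dots,u_n)$. So exactly one germ $\tau\ne\id$ fixing $x$ satisfies $f\circ\tau=f$. We call $\tau$ the involution of the fold. Its linear part is the reflection
$$
v\longmapsto v-2\,\frac{\ell\,d^2f(x)(a,v)}{f_{aa}}\,a .
$$

Suppose that $f$ and $g$ both fold at $x$, with involutions $\tau_1$ and $\tau_2$. Put
$$
\kappa(x)=\frac{f_{ab}\,g_{ab}}{f_{aa}\,g_{bb}}.
$$
At a Bishop point this is $1/(4\gamma^2)$. Assume that $\kappa\ne0,1$. Then $a$ and $b$ are independent, and their span is a complement of the common fixed space of $d\tau_1$ and $d\tau_2$. If we scale $b$ so that $f_{ab}=f_{aa}$, then
\begin{equation}\label{eq:linear}
d\tau_1:\ a\mapsto-a,\ \ b\mapsto b-2a,\qquad
d\tau_2:\ a\mapsto a-2\kappa b,\ \ b\mapsto-b.
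\end{equation}
On this span, $d(\tau_1\tau_2)$ has eigenvalues $\mu^{\pm1}$ with $\mu+\mu^{-1}=4\kappa-2$. Thus $|\mu|\ne1$ exactly when $\kappa\notin[0,1]$.

We use the following theorem of Moser and Webster \cite[Sections~3 and~4]{MW83}; see also \cite[Theorems~2.3 and~3.1]{GS26}. It does not require a real structure.

\begin{theorem}\label{thm:MW}
Let $\tau_1,\tau_2$ be holomorphic involutions of $(\C^N,0)$ whose linear parts are reflections. Assume that the linear part of $\sigma=\tau_1\tau_2$ has an eigenvalue of modulus different from $1$. Then there are holomorphic coordinates $(\xi,\eta,\zeta)\in\C\times\C\times\C^{N-2}$ in which
$$
\tau_j(\xi,\eta,\zeta)=(\Lambda_j\eta,\Lambda_j^{-1}\xi,\zeta),\qquad
\sigma(\xi,\eta,\zeta)=(\mu\xi,\mu^{-1}\eta,\zeta).
$$
Here $\Lambda_1$, $\Lambda_2$ and $\mu=\Lambda_1/\Lambda_2$ are holomorphic functions of $(\xi\eta,\zeta)$.
\end{theorem}

We call $K=(2+\mu+\mu^{-1})/4$ the \emph{Moser--Webster function} of $(\tau_1,\tau_2)$. It is holomorphic near the origin and invariant under both involutions. The coordinates are computed degree by degree, and the only denominators are nonzero constants depending on $\mu(0)$. Hence, when $\mu(0)$ is fixed, each Taylor coefficient of $K$ is a regular function, in the algebraic sense, of a finite jet of $(\tau_1,\tau_2)$.

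\begin{lemma}\label{lem:K}
Let $(\tau_1,\tau_2)$ and $(\tau_1',\tau_2')$ be as in Theorem~\ref{thm:MW}.
\begin{enumerate}[label=(\alph*)]
\item If an invertible formal map $\Psi$ satisfies $\Psi\circ\sigma=\sigma'\circ\Psi$, then $K'\circ\Psi=K$. In particular, $K$ does not depend on the choice of coordinates.
\item Suppose that $\tau_1,\tau_2$ preserve a coordinate $t$, and let $q$ be a common fixed point near $0$. Then the restriction of $K$ to $\{t=t(q)\}$ is the Moser--Webster function at $q$ of the restricted involutions.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a formal series as $h=\sum_jh_j$, where $h_j$ collects the monomials $\xi^k\eta^l\zeta^\nu$ with $k-l=j$. Then $h_j\circ\sigma=\mu^jh_j$. Since $|\mu(0)|\ne1$, every $\sigma$-invariant series is a series in $(\xi\eta,\zeta)$. This applies to $\mu'\circ\Psi$.

Now take $h=\xi'\circ\Psi$. We have $h\circ\sigma=(\mu'\circ\Psi)h$, so $\mu'\circ\Psi=\mu^j$ whenever $h_j\ne0$. As $dh(0)\ne0$, this occurs for some $j\in\{-1,0,1\}$. The value $j=0$ is excluded by $\mu'(0)\ne1$. This proves (a).

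In (b), $t$ is a function of $(\xi\eta,\zeta)$, so we may use it as one of the coordinates $\zeta$. The point $q$ lies on $\xi=\eta=0$. The remaining coordinates are therefore normal coordinates at $q$ for the restricted involutions.
\end{proof}

\subsection{Two convergence theorems}

The first is a well-known consequence of Artin's approximation theorem.

\begin{lemma}\label{lem:artin}
Let $E(v,w)$ be a holomorphic germ with values in $\C^n$, where $w\in\C^n$. Let $w(v)$ be a formal solution of $E=0$ with $w(0)=0$ and $\det\partial_wE(v,w(v))\not\equiv0$. Then any formal solution that agrees with $w$ to sufficiently high order equals $w$, and $w$ converges.
\end{lemma}

\begin{proof}
If $w^*$ is another solution, Taylor's formula gives $A\cdot(w^*-w)=0$, where $A$ is congruent to $\partial_wE(v,w)$ modulo the components of $w^*-w$. If these vanish to sufficiently high order, then $\det A\ne0$, and so $w^*=w$. By \cite{Art68}, there are convergent solutions $w^*$ that agree with $w$ to any given order.
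\end{proof}

The second is due to Gabrielov \cite{Gab73} and to Eakin and Harris \cite{EH77}.

\begin{theorem}\label{thm:EH}
Let $\psi:(\C^k,0)\to(\C^l,0)$ be holomorphic of generic rank $l$, and let $h$ be a formal power series in $l$ variables. If $h\circ\psi$ converges, then $h$ converges. If $h\circ\psi=0$, then $h=0$.
\end{theorem}

\subsection{Charts along an arc}\label{sec:charts}

An \emph{arc} is a holomorphic germ $x:(\C,0)\to(\C^n,0)$. A \emph{chart along $x$} is a germ
$$
\chi:(\C^{1+n},0)\to(\C^n,0),\qquad \chi(t,u)=x(t)+L(t)u,
$$
where $L$ is a holomorphic matrix with $L(0)=0$ and $\det L\not\equiv0$. A statement holds for \emph{small} charts if it holds whenever $L$ is divisible by a sufficiently high power of $t$.

Let $T_t$ be a holomorphic germ at $x(t)$, given for small $t\ne0$. We call the family $T$ \emph{tame} if $T_t(x(t)+t^Nu)$ extends to a holomorphic germ in $(t,u)$ for some $N$. Suppose that $T$ is tame and sends $x(t)$ to $y(t)$, where $y$ is another arc. We will use two consequences of Taylor's formula.
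\begin{enumerate}[label=(\roman*)]
\item For every chart $\chi'$ along $y$ and every small chart $\chi$ along $x$, there is a holomorphic germ $\widetilde T$ of $(\C^{1+n},0)$ that preserves $t$, fixes the $t$-axis, and satisfies $\chi'\circ\widetilde T=T\circ\chi$. We call it the \emph{lift} of $T$.
\item Suppose that $y=x$ and that $L^{-1}\,dT_t(x(t))\,L$ is holomorphic at $t=0$. Then for large $N$, the map $T$ lifts from the chart $x+t^NLu$ to the same chart. The linear part of the lift is the identity in $t$, and the value of this matrix at $t=0$ in $u$.
\end{enumerate}
In (ii), the terms of order at least two in $u$ acquire a factor $t^{N-C}$, with $C$ independent of $N$.

\begin{lemma}\label{lem:tame}
\begin{enumerate}[label=(\alph*)]
\item Let $E(t,u,w)$ be a holomorphic germ with values in $\C^n$, where $w\in\C^n$. Assume that $E(t,0,0)=0$ and $\det\partial_wE(t,0,0)\not\equiv0$. Let $w_t(u)$ be the solution of $E=0$ with $w_t(0)=0$. Then $w_t(t^Nu)$ is holomorphic in $(t,u)$ for some $N$.
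\item If a holomorphic germ $h$ folds at $x(t)$ for small $t\ne0$, then the involutions of these folds form a tame family.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\partial_wE(t,0,0)$, and choose $e$ so that $t^eA^{-1}$ is holomorphic. Substitute $w=t^{e+1}w'$ and $u=t^{2e+2}u'$. Then $t^{-e-1}A^{-1}E=w'+tR(t,u',w')$ with $R$ holomorphic. The implicit function theorem gives (a).

For (b), choose a holomorphic vector $a(t)$ that spans $\ker dh(x(t))$ for $t\ne0$ and has $a(0)\ne0$. Let $H$ be a complement of $a(0)$. We look for the involution in the form $x+u\mapsto x+u+sv$, with $s\in\C$ and $v\in a(t)+H$. Consider the equation
$$
\int_0^1dh(x+u+rsv)\,v\,dr=0.
$$
It holds at $u=0$, $s=0$, $v=a$. There its derivative with respect to $(s,v)$ consists of $\frac12d^2h(a,a)$ and $dh|_H$, and it is invertible for $t\ne0$ by the fold condition. By (a), the solution defines a tame map $T$ with $h\circ T=h$. We cannot have $s\equiv0$, since $dh$ is generically invertible. So $T$ is the involution of the fold.
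\end{proof}

\section{A convergence criterion}\label{sec:criterion}

\subsection{Configurations and their invariants}

\begin{definition}\label{def:configuration}
Two distinct points $x,y$ form a \emph{configuration} for $(f,g)$ if:
\begin{enumerate}[label=(\alph*)]
\item $f$ and $g$ fold at $x$, and $\kappa(x)\notin[0,1]$;
\item $f(y)=f(x)$, and $df(y)$ is invertible;
\item $g$ folds at $y$.
\end{enumerate}
\end{definition}

A configuration gives the involutions $\tau_1,\tau_2$ at $x$, their composition $\sigma$, and their Moser--Webster function $K$. It also gives the involution $\tau_3$ of $g$ at $y$, and the germ
$$
\theta:(\C^n,x)\to(\C^n,y),\qquad f\circ\theta=f.
$$
The map $\theta$ is a fold with involution $\tau_1$. Since $K\circ\tau_1=K$, we have $K=K^*\circ\theta$ for a unique holomorphic germ $K^*$ at $y$. Define germs at $x$ by
\begin{equation}\label{eq:I}
\nu=K^*\circ\tau_3\circ\theta,\qquad
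I=\bigl(K,\ \nu,\ \nu\circ\sigma,\ \dots,\ \nu\circ\sigma^{n-2}\bigr).
\end{equation}
We call the configuration \emph{regular} if $\det dI\not\equiv0$.

The value $\kappa=9/8$ in the next lemma corresponds to $\mu=2$. It is chosen only for convenience.

\begin{lemma}\label{lem:example}
For $n\ge3$, there are germs of $f$ and $g$ at two points $x,y$ that form a regular configuration with $\kappa(x)=9/8$.
\end{lemma}

\begin{proof}
Take coordinates $(\xi,\eta,\zeta_1,\dots,\zeta_{n-2})$ centered at $x$. Define $\mu(\zeta_1)$ by $\mu(0)=2$ and $(2+\mu+\mu^{-1})/4=9/8+\zeta_1$. Put
$$
f=(\xi+\eta,\ \xi\eta,\ \zeta),\qquad g=(\mu\xi+\eta,\ \xi\eta,\ \zeta).
$$
Then $\sigma=(\mu\xi,\mu^{-1}\eta,\zeta)$ and $K=9/8+\zeta_1$.

At $y$, let $f$ be a system of local coordinates $(X,C,\zeta)$. Put
$$
h=X+\sum_{i=2}^{n-2}\zeta_iX^i,\qquad
g=(h+\zeta_1,\ h\zeta_1,\ C,\ \zeta_2,\dots,\zeta_{n-2}).
$$
Then $g$ folds at $y$, and $\tau_3$ exchanges $h$ and $\zeta_1$. Hence
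$$
\nu\circ\sigma^j=9/8+h(\mu^j\xi+\mu^{-j}\eta,\zeta).
$$
At a point with $\eta=0$ and $\zeta=0$, we obtain
$$
d(\nu\circ\sigma^j)\equiv 2^j\,d\xi+2^{-j}\,d\eta+\sum_{i=2}^{n-2}2^{ij}\xi^i\,d\zeta_i
\pmod{d\zeta_1},\qquad 0\le j\le n-2.
$$
The $n-1$ numbers $2,2^{-1},2^2,\dots,2^{n-2}$ are distinct. By the Vandermonde formula, these forms and $dK=d\zeta_1$ are independent for $\xi\ne0$.
\end{proof}

\subsection{Convergence along an arc of configurations}

The following theorem uses neither a real structure nor any assumption on the jet of $(f,g)$ at the origin.

\begin{theorem}\label{thm:criterion}
Let $(f,g)$ be a pair. Suppose that there are arcs $x,y$ such that $(x(t),y(t))$ is a regular configuration for small $t\ne0$, and $\kappa(x(t))$ tends to a point of $\C\setminus[0,1]$. Then:
\begin{enumerate}[label=(\alph*)]
\item Every formal equivalence $(\Phi,F,G)$ from $(f,g)$ to a pair $(f',g')$ converges.
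\item There is an integer $m$ such that a formal equivalence of $(f,g)$ with itself is the identity whenever $\Phi=\id+O(m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: choice of four charts.}
By Lemma~\ref{lem:tame}, the families $\tau_1,\tau_2,\tau_3$ and $\theta$ are tame. For $\theta$, apply part (a) to $f(y+w)-f(x+u)$.

Along $x$, choose a basis that is meromorphic in $t$ and consists of the vectors $a,b$ of \eqref{eq:linear} and $n-2$ vectors fixed by $d\tau_1$ and $d\tau_2$. After multiplying it by a power of $t$, we obtain a holomorphic matrix $L$. By \eqref{eq:linear}, the matrices $L^{-1}d\tau_jL$ are holomorphic at $t=0$. So for large $N_1$, both $\tau_1$ and $\tau_2$ lift to involutions of the chart
$$
\chi_1=x+t^{N_1}Lu .
$$
We also take $N_1$ so large that $\theta\circ\chi_1$ is holomorphic.

The limit of $\kappa$ is not in $[0,1]$. Hence the lifted involutions satisfy the hypotheses of Theorem~\ref{thm:MW} at the origin of $\C^{1+n}$. Let $K_1$ be their Moser--Webster function. By Lemma~\ref{lem:K}(b), its restriction to a slice $t\ne0$ is $K\circ\chi_1$, where $K$ belongs to the configuration $(x(t),y(t))$.

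We claim that $K^*$ is tame. By averaging, choose coordinates $(t,v)$, with $v=0$ on the $t$-axis, in which the lift of $\tau_1$ only changes the sign of $v_1$. Put $P=(v_1^2,v_2,\dots,v_n)$. Invariance under $\tau_1$ gives
$$
K_1=K^0(t,P),\qquad \theta\circ\chi_1=y(t)+\theta^0(t,P)
$$
with $K^0,\theta^0$ holomorphic. For $t\ne0$, the map $\theta$ is a fold, so $\partial_P\theta^0(t,0)$ is invertible. By Lemma~\ref{lem:tame}(a), the inverse of $\theta^0(t,\cdot)$ is tame. Composing it with $K^0$ proves the claim.

Now choose a chart $\chi_2$ along $y$ such that $K_2=K^*\circ\chi_2$ is holomorphic. Next choose a chart $\chi_3$ along $y$ such that $\tau_3$ lifts from $\chi_3$ to $\chi_2$. Finally, put $\chi_4=x+t^{N_4}Lu$ with $N_4>N_1$ large. We then have the following holomorphic lifts:
\begin{itemize}
\item $\tau_1$ and $\tau_2$, from $\chi_1$ to $\chi_1$ and from $\chi_4$ to $\chi_4$;
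\item the identity, from $\chi_4$ to $\chi_1$, with lift $\iota$;
\item $\theta$, from $\chi_4$ to $\chi_2$ and to $\chi_3$, with lifts $\theta_2$ and $\theta_3$;
\item $\tau_3$, from $\chi_3$ to $\chi_2$.
\end{itemize}
If $T$ is any of these lifts, from $\chi_i$ to $\chi_j$, then
\begin{equation}\label{eq:T}
h\circ\chi_j\circ T=h\circ\chi_i\qquad\text{for } h=f \text{ or for } h=g.
\end{equation}
Moreover, $K_1\circ\iota=K_2\circ\theta_2$. By \eqref{eq:I}, each component of $I_4=I\circ\chi_4$ is a composition of $K_1$ or $K_2$ with lifts from this list. So $I_4$ is holomorphic. Since the configurations are regular, $\det\partial_uI_4\not\equiv0$. All of these choices depend only on $(f,g)$ and the arcs.

\emph{Step 2: the conjugated lifts converge.}
Let $\Phi_0$ be a Taylor polynomial of $\Phi$ of high degree. Replace $(f',g')$ by $(f'\circ\Phi_0,g'\circ\Phi_0)$ and $\Phi$ by $\Phi_0^{-1}\circ\Phi$. We may thus assume that $\Phi=\id+O(m)$ with $m$ as large as we wish.

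Let $L_i$ be the matrix of $\chi_i$. Each $\chi_i$ is divisible by $t$, so $(\Phi-\id)\circ\chi_i$ is divisible by $t^m$. Therefore
$$
\Phi_i(t,u)=\bigl(t,\ u+L_i^{-1}\,(\Phi-\id)\circ\chi_i\bigr)
$$
is an invertible formal map, congruent to the identity modulo a high power of $t$. It satisfies $\Phi\circ\chi_i=\chi_i\circ\Phi_i$.

For a lift $T$ in the list, put $T'=\Phi_j\circ T\circ\Phi_i^{-1}$. Let $h$ be as in \eqref{eq:T}, and write $h'\circ\Phi=H\circ h$, where $H=F$ or $H=G$. Then
$$
h'\circ\chi_j\circ T'=H\circ h\circ\chi_j\circ T\circ\Phi_i^{-1}
=H\circ h\circ\chi_i\circ\Phi_i^{-1}=h'\circ\chi_i.
$$
This is a holomorphic system of $n$ equations for the $u$-components of $T'$. The Jacobian of $h$ is not identically zero, and hence neither is that of $h'$. Differentiating in $u$, we find
$$
\bigl(\det\partial_u(h'\circ\chi_j)\bigr)\circ T'\cdot\det\partial_uT'
=\det\partial_u(h'\circ\chi_i)\not\equiv0.
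$$
By Lemma~\ref{lem:artin}, $T'$ converges.

\emph{Step 3: the transported invariants converge.}
By Step 2, the map $\Phi_1$ conjugates the lifts of $\tau_1,\tau_2$ in the first chart to holomorphic involutions. These again satisfy the hypotheses of Theorem~\ref{thm:MW}. By Lemma~\ref{lem:K}(a), the series $K_1\circ\Phi_1^{-1}$ is their Moser--Webster function, so it converges. From $K_1\circ\iota=K_2\circ\theta_2$ we obtain
\begin{equation}\label{eq:descent}
(K_2\circ\Phi_2^{-1})\circ\theta_2'=(K_1\circ\Phi_1^{-1})\circ\iota'.
\end{equation}
The right side converges. The map $\theta_2'$ is holomorphic, and it has generic rank $n+1$ because $\theta_2$ does. By Theorem~\ref{thm:EH}, $K_2\circ\Phi_2^{-1}$ converges.

Each component of $I'=I_4\circ\Phi_4^{-1}$ is a composition of $K_1\circ\Phi_1^{-1}$ or $K_2\circ\Phi_2^{-1}$ with maps $T'$. Hence $I'$ converges.

\emph{Step 4: conclusion.}
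The map $\Phi_4^{-1}$ gives a formal solution $w(t,u)$ of the holomorphic system $I_4(t,w)=I'(t,u)$. Its Jacobian along this solution is $(\det\partial_uI_4)\circ\Phi_4^{-1}\not\equiv0$. By Lemma~\ref{lem:artin}, $\Phi_4$ converges. Thus $\Phi\circ\chi_4=\chi_4\circ\Phi_4$ converges, and Theorem~\ref{thm:EH} shows that $\Phi$ converges. The same theorem, applied to $F\circ f$ and $G\circ g$, gives the convergence of $F$ and $G$. This proves (a).

For (b), let $(f',g')=(f,g)$ and $\Phi=\id+O(m)$. Then $T$ and $T'$ solve the same system and agree to high order. For large $m$, Lemma~\ref{lem:artin} gives $T'=T$ for each of the finitely many lifts. Lemma~\ref{lem:K}(a) gives $K_1\circ\Phi_1^{-1}=K_1$. Then \eqref{eq:descent} and Theorem~\ref{thm:EH} give $K_2\circ\Phi_2^{-1}=K_2$. So $I'=I_4$, and Lemma~\ref{lem:artin} yields $\Phi_4=\id$ for large $m$. By Theorem~\ref{thm:EH}, the maps $\Phi,F,G$ are the identity.
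\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to produce the arcs required by Theorem~\ref{thm:criterion}. Throughout the construction, $n\ge5$. We need a space of two-point jets that stays smooth when the two points collide.

Fix an integer $r\ge2$, to be specified below. Let $\mathcal R$ be the space of polynomials in $X_1,\dots,X_n$ of degree at most $2r+1$ in each variable, and put
$$
J=\C^n\times\C^n\times\mathcal R^{2n}.
$$
For $x,y\in\C^n$, let $\mathfrak a_{x,y}$ be the ideal generated by the polynomials
$$
(X_i-x_i)^{r+1}(X_i-y_i)^{r+1},\qquad 1\le i\le n.
$$
Division by these polynomials associates with each pair $(f,g)$ a holomorphic germ
$$
j_{f,g}:(\C^{2n},0)\to J,\qquad
j_{f,g}(x,y)=\bigl(x,\ y,\ (f,g)\bmod\mathfrak a_{x,y}\bigr).
$$
The remainder has the same $r$-jets at $x$ and at $y$ as $(f,g)$. For $x\ne y$, every choice of these two $r$-jets is realized by an element of $\mathcal R^{2n}$. Put $d=n(2r+1)$. By homogeneity, the remainder of a monomial of degree $k$ vanishes to order at least $k-d$ at $(x,y)=0$. So the $e$-jet of $j_{f,g}$ depends only on the $(e+d)$-jet of $(f,g)$, and it does so polynomially.

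Let $W^*\subset J$ be the set of points $(x,y,f,g)$ with $x\ne y$ such that $df(x)$ and $dg(x)$ have corank one and distinct kernels, and
\begin{equation}\label{eq:Wstar}
f_{ab}\,g_{ab}=\tfrac98\,f_{aa}\,g_{bb}\ \text{ at }x,\qquad f(x)=f(y),\qquad \det dg(y)=0.
\end{equation}
These conditions concern separate parts of the two jets. The admissible first derivatives at $x$ form an irreducible variety of codimension two. Once they are fixed, the first equation in \eqref{eq:Wstar} is a quadric of rank four in the second derivatives, hence irreducible. The last equation defines an irreducible hypersurface. Therefore $W^*$ is irreducible and locally closed, of codimension
$$
2+1+n+1=n+4.
$$

The configurations with $\kappa=9/8$ form a Zariski-open subset of $W^*$. In the example of Lemma~\ref{lem:example}, some Taylor coefficient of $\det dI$ at $x$ is nonzero. On configurations with $\kappa=9/8$, this coefficient is a regular function of finite jets of $(f,g)$ at $x$ and $y$. Indeed, the jets of $\tau_1,\tau_2,\tau_3,\theta$ are given by the implicit function theorem, those of $K$ were discussed after Theorem~\ref{thm:MW}, and those of $K^*$ are determined by $K=K^*\circ\theta$. We fix $r$ so large that the coefficient depends only on the $r$-jets.

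Let $W\subset W^*$ be the set of configurations where this coefficient is nonzero. It is a nonempty Zariski-open subset of $W^*$. Thus its closure $\overline W$ in $J$ contains $W^*$, and $B=\overline W\setminus W$ is an algebraic set. We have
\begin{equation}\label{eq:codim}
\codim\overline W=n+4,\qquad \codim B\ge n+5.
\end{equation}
If $j_{f,g}(x,y)\in W$, then $(x,y)$ is a regular configuration for $(f,g)$ with $\kappa=9/8$.

The next lemma is the only place where we use the absence of a Bishop invariant.

\begin{lemma}\label{lem:closure}
If $(f,g)$ is degenerate, then $j_{f,g}(0,0)\in\overline W$.
\end{lemma}

\begin{proof}
The remainder modulo $\mathfrak a_{0,0}$ has the same $2$-jet as the pair. So we may assume that $(f,g)\in\mathcal R^{2n}$. Let $a,b,\ell,\ell'$ be as in Definition~\ref{def:degenerate}. Since $\overline W$ is closed, we may perturb the linear parts, keeping \eqref{eq:kernels}, and assume that $df(0)$ and $dg(0)$ have corank exactly one. Their images are then $\ker\ell$ and $\ker\ell'$.

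Because $f_{aa}=g_{ab}=0$, there are vectors $v,v'$ with
$$
df(0)v=-\tfrac12d^2f(0)(a,a),\qquad dg(0)v'=-d^2g(0)(a,b).
$$
For small $s\ne0$, put $y_s=sa+s^2v$ and $b_s=b+sv'$. Then
$$
f(y_s)=O(s^3),\qquad dg(y_s)b_s=O(s^2).
$$
Choose linear forms $\lambda,\lambda'$ with $\lambda(a)=\lambda'(b)=1$ and $\lambda(b)=\lambda'(a)=0$. Define
$$
f^s=f-\frac{f(y_s)}{\lambda(y_s)^2}\,\lambda^2,\qquad
g^s=g-\frac{dg(y_s)b_s}{d(\lambda\lambda')(y_s)b_s}\,\lambda\lambda'.
$$
The two denominators are $s^2+O(s^3)$ and $s+O(s^2)$. Hence $(f^s,g^s)\to(f,g)$ as $s\to0$.

By construction, $f^s(y_s)=0=f^s(0)$ and $dg^s(y_s)b_s=0$. The linear parts at the origin are unchanged. Since $\lambda(b)=0$, we still have $f^s_{ab}=0$ and $g^s_{bb}=0$ there. So both sides of the first equation in \eqref{eq:Wstar} vanish. It follows that $(0,y_s,f^s,g^s)\in W^*\subset\overline W$. Now let $s\to0$.
\end{proof}

We next show that the boundary $B$ in general contributes a set of the expected dimension.

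\begin{lemma}\label{lem:general}
There are algebraic subsets $Z_m^{\C}$ of the spaces of $m$-jets of pairs, with $\codim Z_m^{\C}\to\infty$, such that
\begin{equation}\label{eq:small}
\dim_0 j_{f,g}^{-1}(B)\le n-5
\end{equation}
whenever the $m$-jet of $(f,g)$ is not in $Z_m^{\C}$ for some $m$.
\end{lemma}

\begin{proof}
We first show that every $k$-jet has a polynomial extension satisfying \eqref{eq:small}. Put $c=(2r+2)^n$. Let $\mathcal P$ be the affine space of polynomial pairs of degree at most $k+1+c$ with the given $k$-jet.

Consider an ideal of $\C[X]$ of colength at most $c$ whose zero set omits the origin. Choose a linear form $\lambda$ that has no zero on this set. In the quotient ring, $\lambda^{k+1}$ is a unit, and every class is represented by a polynomial of degree at most $c$. Hence $\mathcal P$ maps onto the $2n$-th power of the quotient ring.

We use this to bound the dimension of
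$$
\mathcal I=\{(P,x,y)\in\mathcal P\times\C^{2n}:\ x\ne0,\ y\ne0,\ j_P(x,y)\in B\}.
$$
Over $x\ne y$, the set $W$ is defined in terms of the $r$-jets at $x$ and $y$. The projection from $J$ to these jets is a surjective map of vector bundles, so the same is true of $\overline W$ and $B$. The space $\mathcal P$ also maps onto these jets. By \eqref{eq:codim}, this part of $\mathcal I$ has dimension at most
$$
\dim\mathcal P+2n-(n+5)=\dim\mathcal P+n-5.
$$
Over $x=y\ne0$, the only zero of $\mathfrak a_{x,x}$ is $x$. So $\mathcal P$ maps onto $\mathcal R^{2n}$, and this part of $\mathcal I$ has dimension at most
$$
\dim B+\dim\mathcal P-\dim\mathcal R^{2n}\le\dim\mathcal P+n-5.
$$
Thus the fibre of $\mathcal I$ over a generic $P=(f,g)$ has dimension at most $n-5$.

In the same way, $\{(P,x):x\ne0,\ f(x)=0\}$ has dimension $\dim\mathcal P$. So $f^{-1}(0)$ is finite for generic $P$. The equation $f(x)=f(y)$ holds on $B$. Near the origin, a point of $j_P^{-1}(B)$ with $x=0$ or $y=0$ must therefore be $(0,0)$. This proves \eqref{eq:small} for generic $P\in\mathcal P$.

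We now define the sets $Z_m^{\C}$. Let $\mathcal O$ be the local ring of $(\C^{2n},0)$, with maximal ideal $\m$. Let $\mathfrak b\subset\mathcal O$ be generated by the pullbacks under $j_{f,g}$ of the equations of $B$. Say that $(f,g)$ satisfies $(C_e)$ if there are linear forms $\lambda_1,\dots,\lambda_{n-5}$ on $\C^{2n}$ such that
$$
\dim\mathcal O/(\mathfrak c+\m^{e+1})\le e,\qquad
\mathfrak c=\mathfrak b+(\lambda_1,\dots,\lambda_{n-5}).
$$
For fixed forms, this is a lower bound on the rank of a matrix that depends polynomially on the $(e+d)$-jet of $(f,g)$. So the jets that fail $(C_e)$ form an algebraic set, which we call $Z_{e+d}^{\C}$. For $m\le d$, let $Z_m^{\C}$ be the whole jet space.

By Nakayama's lemma, $(C_e)$ gives $\m^e\subset\mathfrak c$. It therefore implies both $(C_{e+1})$ and \eqref{eq:small}. Conversely, if \eqref{eq:small} holds, generic linear forms make $\mathfrak c$ of finite colength, and $(C_e)$ holds for large $e$.

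Since $Z_{m+1}^{\C}$ projects into $Z_m^{\C}$, the codimensions are nondecreasing. Suppose that they are bounded. Then for large $m$, every component of $Z_{m+1}^{\C}$ of minimal codimension is the full preimage of such a component of $Z_m^{\C}$. There are finitely many components, so one of them has its full preimage in $Z_{m'}^{\C}$ for all $m'\ge m$. No extension of a jet in that component satisfies \eqref{eq:small}. This contradicts the first part of the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $\varphi\mapsto(\varphi,\overline\varphi)$ identifies $\mathcal J^m$ with a real form of the space of $m$-jets of pairs. Put $Z_m=Z_m^{\C}\cap\mathcal J^m$. Its real codimension is at least the complex codimension of $Z_m^{\C}$, so it tends to infinity.

Let $M$ be as in the theorem, and let $(f,g)$ be its pair. By Lemmas~\ref{lem:degenerate} and~\ref{lem:closure}, the origin belongs to $j_{f,g}^{-1}(\overline W)$. The space $J$ is smooth, and $\overline W$ is irreducible of codimension $n+4$. Hence
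$$
\dim_0j_{f,g}^{-1}(\overline W)\ge2n-(n+4)=n-4\ge1.
$$
By Lemma~\ref{lem:general}, $\dim_0j_{f,g}^{-1}(B)\le n-5$. So there is a holomorphic arc $(x(t),y(t))$ through the origin such that $j_{f,g}(x(t),y(t))\in W$ for small $t\ne0$. These are regular configurations with $\kappa=9/8$.

By Theorem~\ref{thm:criterion}(a), every formal equivalence from $M$ to a real-analytic germ converges. If two equivalences agree to high order, composing one with the inverse of the other gives an automorphism $F$ of $M$ that is tangent to the identity to high order. The corresponding $\Phi$ has the same property, because $(f,g):\C^n\to\C^{2n}$ is an immersion. Theorem~\ref{thm:criterion}(b) gives $F=\id$.
\end{proof}

At a point with a nonzero Bishop invariant, each projection has only two sheets, and the Moser--Webster function is the only invariant function. The formal normal form of \cite{MW83} then has the following direct consequence.

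\begin{proposition}\label{prop:bishop}
Let $n\ge3$. Suppose that $M$ has a Bishop invariant $\gamma\in(0,\infty)$ at the origin, and that its multiplier $\mu$ is not a root of unity. Then $M$ has a divergent formal automorphism.
\end{proposition}

\begin{proof}
By \cite[Theorem~2.3]{GS26}, there are formal coordinates in which
$$
\tau_1=(\Lambda\eta,\Lambda^{-1}\xi,\zeta),\qquad \tau_2=(\Lambda^{-1}\eta,\Lambda\xi,\zeta),
$$
and the real structure is $(\overline\xi,\overline\eta,\overline\zeta)$ or $(\overline\eta,\overline\xi,\overline\zeta)$. Here $\Lambda$ is a series in $c=\xi\eta$ and $\zeta$, and $k=\Lambda+\Lambda^{-1}$ has real coefficients. Put
$$
Y=\tfrac12\,\partial_{\zeta_1}k\,(\xi\partial_\xi+\eta\partial_\eta)-c\,\partial_ck\;\partial_{\zeta_1}.
$$
If this is zero, take $Y=\partial_{\zeta_1}$ instead. In both cases $Y$ is nonzero and real, and $Yk=0$. Since $\Lambda(0)\ne\pm1$, we also have $Y\Lambda=0$, so $Y$ is invariant under $\tau_1$ and $\tau_2$.

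For every real series $h(\zeta_1)=O(\zeta_1^2)$, the map $\Phi=\exp(hY)$ commutes with both involutions and with the real structure. It therefore induces a formal automorphism $F$ of $M$. Adding $A\zeta_1^j$ to $h$ first changes $\Phi$ in degree $j+\operatorname{ord}Y$, by $A$ times a nonzero polynomial. This remains true in the original holomorphic coordinates. Choosing the coefficients of $h$ successively, we can make $\Phi$ divergent there. Then $F$ diverges, because $(f,g)$ is an immersion.
\end{proof}

\begin{corollary}\label{cor:generic}
Let $N$ be a compact real-analytic manifold of dimension $n\ge5$. For some $m$, there is a $C^m$-open and dense subset of the real-analytic immersions $N\to\C^n$ for which the conclusion of Theorem~\ref{thm:main} holds at every complex tangent without a Bishop invariant.
\end{corollary}

\begin{proof}
Choose $m$ with $\codim Z_m>n$. Cover $N$ by finitely many compact subsets of real-analytic coordinate charts. Require that, at each point of these sets, the $m$-jet of the immersion, translated to the origin, lie outside $Z_m$. This condition is $C^m$-open, since $Z_m$ is closed. It is dense among smooth immersions by Thom's transversality theorem, applied to the strata of $Z_m$. Real-analytic maps are $C^m$-dense among smooth maps, so the condition is also dense among real-analytic immersions.
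\end{proof}

Two questions remain open here. First, our count of equations does not cover $n\le4$. For $n=4$, one can still use Theorem~\ref{thm:criterion}, but the limit of $\kappa$ can no longer be prescribed. Second, Theorem~\ref{thm:main} does not decide which individual germs are exceptional. In particular, it does not determine the quadrics with $p\ge2$ for which formal equivalence to the quadric implies holomorphic equivalence.

\end{document}
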